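# On character varieties of the fundamental groups of smooth complex algebraic varieties and the geometric P=W conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every smooth complex projective variety $M$ and every reductive group $G$, the normalization of each irreducible component of the character variety $X(\pi_1(M),G)$ has symplectic singularities, is rationally connected, and has a log Calabi–Yau compactification with maximal boundary. When the Hitchin map has connected fibres, it identifies the skeleton of this compactification with the Hitchin base. As applications we prove the geometric P=W conjecture for closed Riemann surfaces and obtain new restrictions on the fundamental groups of smooth projective varieties.

## 1. Introduction

This paper asks which varieties occur as character varieties $X(\Gamma,G)=\mathrm{Hom}(\Gamma,G)/\!/G$ when $\Gamma$ is the fundamental group of a smooth complex algebraic variety. Any answer restricts the groups in Serre's problem.

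Without a hypothesis on $\Gamma$ there is essentially no restriction. Kapovich and Millson [KM] showed that every affine variety over $\mathbb Q$, minus a closed subset without real points, is an open subset of $X(\Gamma,PO(3))$ for some Artin group and for some Shephard group $\Gamma$. For fundamental groups of smooth varieties there are local restrictions: suitable germs are quadratic cones in the compact case [GM], [Si1] and quasi-homogeneous cones in general [KM]. These say nothing about the birational type of a component. Global structure theorems are known in rank one [Ar], [Si2] and rank two [CS].

We prove three theorems. The terms in them are recalled in §§2–4.

**Theorem 1.1.** *Let $M$ be a smooth connected complex projective variety and $G$ a complex reductive group. Let $N$ be the normalization of an irreducible component $Z$ of $X(\pi_1(M),G)$, of dimension $n>0$. Then:*

1. *$n$ is even and $N$ has symplectic singularities. In particular they are canonical, rational and Gorenstein.*
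2. *There is a projective log canonical pair $(N^+,D^+)$, with $D^+$ reduced and ample, such that $N=N^+\setminus D^+$ and $K_{N^+}+D^+\sim0$. Its dual complex $\Sigma$ has dimension $n-1$.*
3. *$N^+$ is rationally connected.*

The cone over $\Sigma$ is a space $\mathrm{Sk}$ of valuations of $\mathbb C(N)$, called the skeleton. It depends only on the group $\pi_1(M)$ and on $Z$. The complex structure of $M$ gives another cone, the image of the Hitchin map $h$. This map is not algebraic on $N$.

**Theorem 1.2.** *In the situation of Theorem 1.1, the Hitchin map extends by continuity to the real valuations of $\mathbb C(N)$. It induces a proper $\mathbb R_+$-equivariant surjection $h:\mathrm{Sk}\to h(Z)$. If the Hitchin map has connected fibres on the normalization of the corresponding variety of Higgs bundles, then $h:\mathrm{Sk}\to h(Z)$ is a homeomorphism.*

For Riemann surfaces this yields the geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson [KNPS], [Si4], including its version for singular character varieties [MMS].

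**Theorem 1.3.** *Let $\Gamma$ be the fundamental group of a closed Riemann surface of genus at least two. Let $Z$ be a component of $X(\Gamma,G)$, where $G$ is $GL_r$ or a nontrivial connected semisimple group, or let $Z$ be a twisted character variety of coprime rank and degree. Let $h:Z\to\mathbb C^{n/2}$ be the Hitchin map, $N_\infty$ the complement of a large compact subset of $N$, and $\alpha:N_\infty\to\mathbb D$ the natural map to the dual boundary complex. Then there is a homotopy commutative diagram*
$$
\begin{array}{ccc}
N_\infty&\xrightarrow{\ h\ }&\mathbb C^{n/2}\setminus 0\\
{\scriptstyle\alpha}\big\downarrow&&\big\downarrow\\
\mathbb D&\longrightarrow&S^{n-1}
\end{array}
$$
*whose bottom arrow is a homotopy equivalence. Moreover $\Sigma$ is homeomorphic to $S^{n-1}$.*

In §10 we extend Theorem 1.1 to non-compact varieties with boundary monodromy of finite order, and we apply it to Serre's problem. Boundary monodromy of infinite order and irregular singularities are not treated.

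Earlier results concern mainly surface groups. Symplectic singularities were established for $GL_r$ and $SL_r$ by Bellamy and Schedler [BS]. Log Calabi–Yau compactifications were constructed by Whang [Wh] for $SL_2$ and punctured surfaces, in [MMS] in genus one, and recently by Su [Su2] for relative character varieties under a genericity condition that makes all representations irreducible. The geometric P=W conjecture has been treated in genus one [MMS], in the Painlevé cases [NS] and for $SL_2$ [AFF]. The homotopy type of $\mathbb D$ was found for certain punctured surfaces in [Si4], [Su1]. In higher dimension, the closest result I know is Verbitsky's theorem [Ve] that trianalytic subvarieties of hyperkähler manifolds have smooth normalization. It applies at irreducible representations.

The proofs rest on two observations. First, Hitchin's metric has a Kähler potential, the energy, which grows like the square of the logarithm of the coordinates of $N$. This forces the symplectic volume form to have logarithmic poles and leads to Theorem 1.1 (§§4–6). Second, the symplectic form is unimodular at each point of the skeleton. This forces the values of such a valuation to be rational combinations of periods of its spectral curve, so $h$ has countable fibres on $\mathrm{Sk}$ (§§7–8). The Poincaré inequality for the Ricci-flat metric then shows that each fibre is a point (§9).

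Several tools are borrowed. Finite Monge–Ampère mass is used to control singularities in [EGZ]. The skeleton of a volume form comes from [KS], and the concentration of volume near it from [BJ]. The limiting norms of §7 and their behaviour along non-critical paths follow [Pa], [KNPS] and [Mo]. The extension of the Hitchin map to the boundary goes back, for $SL_2$, to [DDW].

## 2. Dual complexes and skeleta

Let $N\subset\mathbb C^e$ be a normal irreducible affine variety of dimension $n$, and put
$$\ell=\log(1+\|z\|^2).$$
We write $\lesssim$ and $\asymp$ for inequalities up to positive constant factors. A finite morphism of affine varieties preserves $1+\ell$ up to $\asymp$.

A *good model* is a smooth projective variety $\bar N$ with a reduced divisor $D$ such that:

- $\tilde N=\bar N\setminus D$ is a resolution of $N$, isomorphic over the smooth locus;
- $D$ and the closure of the exceptional locus form a simple normal crossing (snc) divisor;
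- the map $\bar N\to\mathbb P^e$ is a morphism.

The pull-back $H$ of the hyperplane at infinity is big and has support $D$. The *dual boundary complex* $\mathbb D$ is the dual complex of $D$.

Valuations of $\mathbb C(N)$ will be real and trivial on $\mathbb C$, with the topology of pointwise convergence. Suppose that $x_1,\dots,x_k$ are local equations of the components of an snc divisor through a stratum. Weights $w_j\ge0$ define a *monomial* valuation with $v(x_j)=w_j$. The monomial valuations of $D$ form the cone over $\mathbb D$.

Let $s_j$ be the section defining the component $D_j$. Choose metrics for which the sets $\{|s_j|<1\}$ are thin neighbourhoods of the $D_j$. For $x\in\tilde N$ let $v_x$ be the monomial valuation with weights $\max(0,-\log|s_j(x)|)$. Outside a compact set, the ray through $v_x$ is a point $\alpha(x)\in\mathbb D$. Up to homotopy, $\mathbb D$ and $\alpha$ do not depend on the compactification; see [Pay], [MMS]. If $N$ is singular, $N_\infty$ in Theorem 1.3 is taken in $\tilde N$.

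Now suppose that $(N^+,D^+)$ is a projective log canonical pair, that $N=N^+\setminus D^+$ has canonical singularities, and that $\operatorname{div}\Omega=-D^+$ for a rational $n$-form $\Omega$. Take a smooth projective model on which $\operatorname{div}\Omega$ has snc support. The *skeleton* $\mathrm{Sk}$ is the set of monomial valuations of the polar divisor of $\Omega$.

**Theorem 2.1.**

(a) *$\mathrm{Sk}$ does not depend on the model. It is the cone over the dual complex $\Sigma$ of any dlt modification of $(N^+,D^+)$* ([JM], [dFKX]).

(b) *$\Sigma$ has the same dimension at all its points* ([Ko, Theorem 4.40]).

(c) *If a good model is a log resolution of $(N^+,D^+)$, then $\mathbb D$ is homotopy equivalent to $\Sigma$* ([dFKX, Theorem 28]).

## 3. Harmonic bundles on curves

Let $C$ be a closed Riemann surface of genus at least two, with a conformal metric, and put $X_r=X(\pi_1(C),GL_r)$. A semisimple representation has a harmonic metric. This writes its flat connection as $\nabla+\Phi+\Phi^*$, with $\nabla$ unitary and $\Phi$ a Higgs field. One obtains a homeomorphism of $X_r$ with the moduli space of semistable Higgs bundles of degree zero [Si3]. So $X_r$ has two algebraic structures, called *Betti* and *Dolbeault*.

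The Hitchin map
$$h:X_r\to\mathcal A=\bigoplus_{j=1}^rH^0(C,K_C^j)$$
is given by the characteristic polynomial of $-2\Phi$; the factor is for convenience. It is proper, and it is algebraic in the Dolbeault structure. It is equivariant for the actions $\Phi\mapsto t\Phi$ and $t\cdot(a_j)=(t^ja_j)$ of $\mathbb C^\times$. Put $|a|=\max_j\|a_j\|^{1/j}$. Let $E$ be the energy of the harmonic metric, a constant multiple of $\|\Phi\|_{L^2}^2$.

**Theorem 3.1** ([Hi, §§6, 9], [Fu], [Go], [Sp]). *The irreducible locus of $X_r$ is smooth in both structures, with the same underlying smooth manifold. Its $L^2$ metric is hyperkähler, with Dolbeault complex structure $I$ and Betti complex structure $J$. Up to constant factors:*

(a) *the $J$-holomorphic symplectic form is Goldman's algebraic form $\sigma$, given by cup product and trace on $H^1(C,\operatorname{End}V)$;*

(b) *the Kähler form of $J$ is $\omega=dd^cE$;*

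(c) *the action of $t\in\mathbb C^\times$ multiplies the $I$-holomorphic symplectic form by $t$.*

The length of a tangent vector is the least $L^2$ norm of an infinitesimal deformation of the Higgs bundle that represents it. Hence, if $\xi$ generates the action of $\mathbb R_+$,
$$|dE|\lesssim\sqrt E,\qquad|\xi|\lesssim\sqrt E,\qquad|dh_j|\lesssim\sup_C|\Phi|^{j-1}.\tag{1}$$

**Lemma 3.2.** *For harmonic bundles of rank $r$ with $\sup|\Phi|\le R$ we have, uniformly as $R\to\infty$,*
$$\sup_C\big(|\nabla\Phi|+|[\Phi,\Phi^*]|\big)=o(R^2).$$

*Proof.* Suppose not, and rescale by $R$ around points where the estimate fails. The rescaled Higgs fields and curvatures are bounded. By Uhlenbeck compactness and elliptic regularity, a subsequence converges smoothly on compact sets to a solution of Hitchin's equations on $\mathbb C$ with bounded Higgs field $\phi\,dz$.

By the Weitzenböck formula, $\Delta|\phi|^2$ is a combination of $|\nabla\phi|^2$ and $|[\phi,\phi^*]|^2$ with positive coefficients. A bounded subharmonic function on $\mathbb C$ is constant. So both terms vanish, a contradiction. ∎

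**Lemma 3.3.** *On $X_r$ we have $1+\ell\asymp1+\sqrt E\asymp1+\sup|\Phi|\asymp1+|h|$.*

*Proof.* The Bochner inequality for harmonic maps and the mean value inequality give $\sup|\Phi|\asymp\sqrt E$. Clearly $|h|\lesssim\sup|\Phi|$. If $R=\sup|\Phi|\to\infty$ and $|h|=o(R)$, then $\Phi/R$ is asymptotically nilpotent, and by Lemma 3.2 asymptotically normal. This is impossible, so $\sup|\Phi|\lesssim1+|h|$.

Fix a finite symmetric generating set of $\pi_1(C)$. In a unitary frame, the holonomies of the generators have $\log\|\rho(s)\|\lesssim\sup|\Phi|$. Hence $\ell\lesssim1+\sqrt E$.

For the converse, let $q_j$ be homogeneous generators, of degrees $d_j$, of the conjugation invariants of tuples of matrices. The tuples of norm one that have least norm in their orbit form a compact set, on which the $q_j$ have no common zero. So every closed orbit contains a tuple of norm $\lesssim\max|q_j|^{1/d_j}$.

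Thus for semisimple $\rho$ some point of $GL_r/U(r)$ is moved a distance $\lesssim1+\ell$ by each generator. Lift a fixed triangulation of $C$ to the universal cover, map its vertices equivariantly to the orbit of this point, and extend by geodesic coning. In nonpositive curvature this map has Lipschitz constant $\lesssim1+\ell$. The harmonic map minimizes energy, so $\sqrt E\lesssim1+\ell$. ∎

## 4. Bialgebraic subvarieties

For $M$ and $G$ as in Theorem 1.1, the space $X=X(\pi_1(M),G)$ also has a Dolbeault algebraic structure with a $\mathbb C^\times$-action [Si3, §§7, 9]. Choose an embedding $G\subset GL_r$, and a morphism $C\to M$ from a curve of genus at least two that is surjective on fundamental groups. The induced map
$$F:X\to X_r$$
is equivariant, and it is a morphism in both structures [Si3]. It is finite in the Betti structure [Vi]. We pull back $E$ and $h$ by $F$.

Call a closed subset *bialgebraic* if it is algebraic in both structures; compare [Si2]. The closure of a set that is constructible in both structures is bialgebraic.

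**Lemma 4.1.** *A bialgebraic set has the same irreducible components in both structures.*

*Proof.* The singular locus of either structure has local topological codimension at least two. So it does not separate any connected component of the smooth locus of the other. In both structures, therefore, the irreducible components are the closures of the connected components of the common smooth locus. ∎

In particular the components of $X$ are bialgebraic and $\mathbb C^\times$-invariant.

**Proposition 4.2.** *Let $Z\subset X$ be irreducible and bialgebraic of dimension $n$, with Betti normalization $N$. Then $n$ is even. There is an open set $Z^0\subset Z$, whose complement is bialgebraic of codimension at least two, such that its preimage $N^0\subset N$ is smooth, homeomorphic to $Z^0$, and hyperkähler. On $N^0$:*

(a) *the form $\sigma$ is algebraic, $\omega=dd^cE$, and the estimates for $dE$ and $dh_j$ in (1) hold;*

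(b) *the form $\Omega=\sigma^{n/2}$ has no zeros, and $\omega^n$ is a constant multiple of $\Omega\wedge\bar\Omega$.*

*If $Z$ is $\mathbb C^\times$-invariant, so is $Z^0$. In that case the estimate for $\xi$ holds too, and $\operatorname{vol}(t\cdot W)=t^n\operatorname{vol}(W)$ for $t>0$ and $W\subset N^0$.*

*Proof.* Stratify $X_r$ by the ranks $r_i$ and multiplicities $m_i$ in the decomposition $V=\bigoplus V_i^{m_i}$ into distinct irreducibles. Consider the stratum containing a dense open subset of $Z_1=F(Z)$.

The direct sum map $\prod X_{r_i}\to X_r$ is finite. The preimage of the stratum consists of the tuples of distinct irreducibles. Permutations preserving ranks and multiplicities act freely on these tuples. The quotient $S$ is smooth in both structures, and it maps to the stratum by a finite bijection that is a morphism in both. Give $S$ the sum of the hyperkähler metrics of the factors, with weights $m_i$. Its potential is $\sum m_iE(V_i)=E(V)$, and Theorem 3.1 and (1) hold on it.

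The preimage of $Z_1$ in $S$ is algebraic for $I$ and for $J$. A complex analytic set is nonsingular exactly where it is a smooth real submanifold, so the two nonsingular loci agree. This locus $Y$ is a hyperkähler submanifold. Hence $n$ is even.

Let $d$ be the degree of $Z\to Z_1$. Remove from $Z_1$ the closure of the set of points that lie outside the image of $Y$ or do not have exactly $d$ preimages in $Z$. Let $Z^0$ be the preimage of what remains. Its complement is a proper bialgebraic subset. All components of this complement have even dimension, by the previous paragraph, so its codimension is at least two.

The variety $N^0$ is finite of degree $d$ over an open subset of $Y$, with $d$ points in every fibre. So it is étale over $Y$ and homeomorphic to $Z^0$. Pull back the hyperkähler structure. Assertion (b) holds on any hyperkähler manifold. The same identity for $I$, together with Theorem 3.1(c), gives the scaling of volume. All the sets we removed are invariant if $Z$ is. ∎

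In §§5–8, $Z$ is any irreducible bialgebraic set of dimension $n>0$. So Theorem 1.1 will be proved for all such sets.

## 5. Growth of volume

Fix a good model. The form $\theta=dd^c\ell$ extends to a smooth semipositive form on $\bar N$. The sets $N(R)=\{\ell\le R\}\subset\tilde N$ are compact. By Lemma 3.3 there is $\kappa\ge1$ with
$$\kappa^{-1}\ell^2-\kappa\le E\le\kappa(\ell^2+1).\tag{2}$$
So $E$ extends from $N^0$ to a locally bounded plurisubharmonic function on $\tilde N$.

We use the Bedford–Taylor products of such functions [BT]. They have locally finite mass and put no mass on proper analytic subsets. Thus all integrals below may be taken over $N^0$.

**Lemma 5.1.** *Let $u,u'$ be locally bounded plurisubharmonic functions on an open set $U\subset\tilde N$, smooth on $U\cap N^0$. Suppose that $u\ge u'$ outside a compact set $K\subset U$. Let $\beta$ be a smooth closed positive $(n-k,n-k)$-form. Then*
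$$\int_{\{u<u'\}}(dd^cu')^k\wedge\beta\le\int_K(dd^cu)^k\wedge\beta.$$

*Proof.* The function $\max(u,u')$ equals $u$ outside $K$. By Stokes' theorem, replacing $u$ by it does not change the right side. It equals $u'$ on the open set $\{u<u'\}\cap N^0$. ∎

**Lemma 5.2.** *For large $R$ we have $\int_{N(R)}\omega^n\asymp R^n$. If $\beta$ is as above on $\tilde N$ and $\theta^k\wedge\beta\not\equiv0$, then $\int_{N(R)}\omega^k\wedge\beta\gtrsim R^k$.*

*Proof.* For the upper bound take $U=\{\ell<4R\}$, $K=N(3R)$, $u=17\kappa R(\ell-2R)$ and $u'=E$. The hypothesis of Lemma 5.1 follows from (2). Since $u<0\le E$ on $N(R)$,
$$\int_{N(R)}\omega^n\le(17\kappa R)^n\int_{\bar N}\theta^n.$$
For the lower bounds take $U=\tilde N$, $K=N(3\kappa R)$, $u=E$ and $u'=R(\ell+1)$. This gives
$$\int_{N(3\kappa R)}\omega^k\wedge\beta\ge R^k\int_{\{\ell+1<R/\kappa\}}\theta^k\wedge\beta.\qquad∎$$

**Proposition 5.3.** *The form $\Omega$ is regular on $\tilde N$ and has at most simple poles along $D$. Some point of $\bar N$ lies on $n$ of its polar components.*

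*Proof.* By Proposition 4.2(b) and Lemma 5.2, $\int_{N(R)}\Omega\wedge\bar\Omega\asymp R^n$. In particular $\Omega$ is locally square integrable on $\tilde N$, hence regular.

In a chart where $D=\{x_1\cdots x_k=0\}$ we have $\ell=\sum a_j\log|x_j|^{-2}+O(1)$, with $a_j\ge1$. A pole of order at least two would make the integral grow exponentially. If at most $n-1$ polar components passed through each point, the integral would be $O(R^{n-1})$. ∎

**Proposition 5.4.** *For every $m\ge1$, the space $H^0(\bar N,m(K_{\bar N}+D))$ is spanned by $\Omega^m$.*

*Proof.* A section has the form $f\Omega^m$, with $f$ regular on $N^0$ and hence on $N$. Suppose that $f$ is not constant. Put $\psi=\log(1+|f|^2)$, so that $\psi\le m|f|^{2/m}$. Since $f\Omega^m$ has logarithmic poles, integration in the charts above gives
$$\int_{N(R)}\psi\,\omega^n\lesssim R^n.\tag{3}$$

Choose a smooth convex decreasing function $\tau$ that is positive on $[0,1)$ and zero on $[1,\infty)$. Put $\eta=\tau(E/R^2)$. This is a difference of locally bounded plurisubharmonic functions. By (2) there are constants $c,c'>0$ such that, for large $R$, it is at least $\tau(1/2)$ on $N(cR)$ and vanishes outside $N(c'R)$. Since $|dE|^2\lesssim E$, we have $dd^c\eta\wedge\omega^{n-1}\lesssim R^{-2}\omega^n$.

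Apply Lemma 5.2 with $\beta=dd^c\psi$, integrate by parts, and use (3):
$$R^{n-1}\lesssim\int\eta\,dd^c\psi\wedge\omega^{n-1}=\int\psi\,dd^c\eta\wedge\omega^{n-1}\lesssim R^{n-2}.$$
This is false for large $R$. ∎

## 6. Minimal models

We now prove Theorem 1.1.

The form $\Omega$ trivializes $K_N$ and is regular on a resolution. So $N$ has canonical singularities, which are rational and Gorenstein. The form $\sigma$ extends across codimension two to a symplectic form on the smooth locus. By Namikawa [Na, Theorem 6], a rational Gorenstein variety with such a form has symplectic singularities. This proves part 1.

Let $H'$ be the pull-back of a general hyperplane, and put $\Delta=D-\epsilon H+\epsilon H'$ with $\epsilon>0$ small and rational. The pair $(\bar N,\Delta)$ is klt, $\Delta$ is big, and
$$K_{\bar N}+\Delta\sim_{\mathbb Q}D_0:=\operatorname{div}\Omega+D\ge0.$$
By [BCHM, Theorem 1.2 and Corollary 3.9.2], such a pair has a minimal model $\varphi:\bar N\dashrightarrow N'$ on which $K_{N'}+\Delta'$ is semiample. By Proposition 5.4, $K_{N'}+\Delta'\sim_{\mathbb Q}0$.

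Write $\Delta'\sim_{\mathbb Q}A+B$ with $A$ ample and $B$ effective. For small $\delta>0$ the pair $(N',(1-\delta)\Delta'+\delta B)$ is klt and log Fano. Such varieties are rationally connected [Zh]. Part 3 will follow, since this property is birational.

We claim that $\varphi$ contracts exactly the components of $D_0$. They are contracted because $\varphi_*D_0$ is effective and $\mathbb Q$-linearly trivial. Conversely, by the definition of a minimal model, $K_{\bar N}+\Delta$ is $\mathbb Q$-linearly equivalent to an effective divisor containing every contracted divisor. By Proposition 5.4 this divisor is $D_0$.

Thus $\operatorname{div}\Omega=-D'$ on $N'$, where $D'=\varphi_*D$. Also no prime divisor of $N$ is contracted, since $\Omega$ has no zeros on $N^0$. The prime divisors of $N'\setminus D'$ are therefore divisors of $\tilde N$, and they include all divisors of $N$. By normality,
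$$\bigcup_mH^0(N',mD')=\mathbb C[N].\tag{4}$$

The divisor $D'$ is big, and its section ring is finitely generated [BCHM, Corollary 1.3.2]. Let $N^+$ be its ample model and $D^+$ the image of $D'$. By (4), $N^+\setminus D^+=N$. On $N^+$ we have $\operatorname{div}\Omega=-D^+$. The pair is log canonical, because a logarithmic form has at most simple poles on every birational model. Finally $\dim\Sigma=n-1$ by Proposition 5.3. ∎

## 7. Limits of harmonic metrics

Fix $b>0$. A *scaled point* is a pair $(x,R)$ with $x\in N$, $R\ge1$ and $\ell(x)\le bR$. For $q\in\mathbb C[N]$ put
$$|q|_{x,R}=|q(x)|^{1/R},\qquad h(x,R)=R^{-1}\cdot h(x).$$
The goal of this section is the following continuity property.

**Proposition 7.1.** *Given $b$ and $\delta>0$, there are a finite set $P\subset\mathbb C[N]$ and $\epsilon>0$ with the following property. If $R,R'>1/\epsilon$ and $\big||q|_{x,R}-|q|_{x',R'}\big|<\epsilon$ for all $q\in P$, then $\|h(x,R)-h(x',R')\|<\delta$.*

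Consider a family of scaled points and an ultrafilter along which $R\to\infty$. Let $L$ be the ring of families of complex numbers $c$ with $|c|^{1/R}$ bounded, modulo those with $|c|^{1/R}\to0$. It is a field. The limit of $|c|^{1/R}$ is a non-archimedean absolute value on it, trivial on $\mathbb C$ and taking all positive values.

Apply the same construction to the flat bundles on $C$ with their harmonic metrics. By Lemma 3.3, $\sup|\Phi|\lesssim R$. So we obtain a local system $V$ of $L$-vector spaces, with norms $\|\cdot\|_y$ depending continuously on $y\in C$. Any two of these norms, compared by parallel transport, have a common orthogonal basis, because this is true of Hermitian metrics. Here *orthogonal* means $\|\sum c_je_j\|=\max|c_j|\|e_j\|$.

Put $a=\lim h(x,R)$. Its roots $\lambda_1,\dots,\lambda_r$, listed with multiplicity, are multivalued holomorphic one-forms. Choose a nonempty finite set $T\subset C$ outside which they are unbranched and distinct roots take distinct values.

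A smooth path $\gamma$ is *non-critical* if, except possibly at its initial point when that lies in $T$, it avoids $T$ and satisfies $\operatorname{Re}(\lambda_i-\lambda_j)(\gamma')\ne0$ whenever $\lambda_i\ne\lambda_j$. A flat basis $(e_j)$ *splits* the norm on a path or open set if it is orthogonal at every point and $d\log\|e_j\|=\operatorname{Re}\lambda_j$.

**Lemma 7.2.** *The norm is split on every non-critical path, and near every point outside $T$.*

*Proof.* First let $\gamma:[0,1]\to C\setminus T$ be non-critical. Order the roots so that the functions $\mu_j=\operatorname{Re}\lambda_j(\gamma')$ are nonincreasing in $j$. In a $\nabla$-parallel frame, flat sections solve $u'=R\,\Theta(t)u$ with $\Theta$ Hermitian. By Lemma 3.2, $\|\Theta'\|=o(R)$ and the eigenvalues of $\Theta$ tend to the $\mu_j$.

The logarithm of the norm of parallel transport on $\wedge^j$ is therefore at most
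$$R\int(\mu_1+\dots+\mu_j)\,dt+o(R).\tag{5}$$
We claim that equality holds. This is clear for $j=r$. If $\mu_j>\mu_{j+1}$, the top eigenvalue on $\wedge^j$ is separated from the others, and its unit eigenvector $w$ satisfies $\|w'\|=o(R)$. Write $u=cw+u^\perp$. The gap dominates the $o(R)$ terms, so the cone $\|u^\perp\|\le|c|$ is preserved by the flow. Inside this cone $|c|$ grows as in (5). The remaining $j$ follow because the logarithms of the norms are concave in $j$, while (5) is affine between gaps.

Put $a_j(s,t)=\int_s^t\mu_j$. In the limit, the relative position of the norms at $\gamma(s)$ and $\gamma(t)$ is given by the numbers $a_j(s,t)$. By continuity this remains true when $\gamma(0)\in T$.

Choose a basis that is orthonormal at $\gamma(0)$ and orthogonal at $\gamma(1)$, with $\log\|e_j\|_{\gamma(1)}=a_j(0,1)$. Put $F_j=e_1\wedge\dots\wedge e_j$ and $G_j=e_j\wedge\dots\wedge e_r$. Transporting $F_j$ forwards from $0$ and $G_j$ backwards from $1$, we get
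$$\log\|F_j\|_{\gamma(s)}\le\sum_{i\le j}a_i(0,s),\qquad\log\|G_j\|_{\gamma(s)}\le\sum_{i\ge j}a_i(0,s),$$
with equality for $F_r$.

The natural map $\wedge^jV\otimes\wedge^{r-j+1}V\to V\otimes\wedge^rV$ has norm at most one and sends $F_j\otimes G_j$ to $\pm e_j\otimes F_r$. Hence $\log\|e_j\|_{\gamma(s)}\le a_j(0,s)$. These bounds add up to $\log\|F_r\|_{\gamma(s)}$. So they are equalities and the basis is orthogonal.

Finally let $y\notin T$, and take a short non-critical segment through $y$. Every point near $y$ lies on a nearby non-critical path with the same ends. Our basis depends only on the ends, so it splits the norm near $y$. ∎

Norms with orthogonal bases extend to any valued extension of $L$, and Lemma 7.2 persists. Over such a field, call a norm on a local system *harmonic* if two conditions hold:

- outside a finite set, it locally has a flat orthogonal basis with all $\log\|e_j\|$ harmonic;
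- near the finite set, it is comparable to a constant norm.

Its *forms* are the multiset of the $d\log\|e_j\|$. They are determined by the relative positions of nearby norms.

**Lemma 7.3.** *The forms of a harmonic norm depend only on the semisimplification of the local system.*

*Proof.* Let $W\subset V$ be a sub-local system of rank $k$, and $w$ a local flat generator of $\wedge^kW$. In terms of Plücker coordinates,
$$\log\|w\|=\max_{|I|=k}\Big(\log|w_I|+\sum_{i\in I}\log\|e_i\|\Big).$$
This function is subharmonic, and it extends subharmonically across the finite set. Its differential is globally defined, so its Laplacian has total mass zero on $C$. Thus it is harmonic, and a single $I$ attains the maximum on the whole disc of definition.

It follows that $W$ has a basis $e_i+\sum_{j\notin I}c_{ij}e_j$, $i\in I$, with $\|c_{ij}e_j\|\le\|e_i\|$ on the disc. These vectors and the $e_j$, $j\notin I$, form an orthogonal basis with the same norms as before. Hence the induced norms on $W$ and $V/W$ are harmonic, and their forms together are those of $V$.

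It remains to compare two harmonic norms $\|\cdot\|$ and $\|\cdot\|'$ on the same $V$. Apply the above to the graph of a scalar $c$ in $V\oplus V$. It shows that $\max(\|\cdot\|,|c|\,\|\cdot\|')$ is harmonic, and that on a fixed disc its forms are taken from a fixed finite list. Relative positions depend continuously on $|c|$, so the forms do not depend on $c$. For small $|c|$ this norm is $\|\cdot\|$, and for large $|c|$ it is $|c|\,\|\cdot\|'$. ∎

*Proof of Proposition 7.1.* Suppose there is a counterexample for each $(P,\epsilon)$. Pass to the limit along an ultrafilter containing the tails of this directed set. We obtain local systems $V,V'$ over fields $L,L'$, with $a\ne a'$.

The maps $\mathbb C[N]\to L$ and $\mathbb C[N]\to L'$ induce the same seminorm. So they agree in a common valued extension of $L$ and $L'$. There $V$ and $V'$ have the same character, hence the same semisimplification. Lemmas 7.2 and 7.3 give $a=a'$. ∎

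For a valuation $v$ put $|q|_v=e^{-v(q)}$. Every valuation is a limit of scaled points. Indeed, given $P$, take a smooth projective model on which the divisors of all $q\in P$ lie in one snc divisor. If its components through the centre of $v$ have equations $x_j$, take points with $|x_j|\asymp e^{-Rv(x_j)}$.

We may therefore define $h(v)=\lim h(x,R)$. Proposition 7.1 remains true when scaled points are replaced by their limits, so $h$ is continuous on valuations. Clearly $h(tv)=t\cdot h(v)$. By Lemma 3.3,
$$|h(v)|\asymp\max(0,-v(z_1),\dots,-v(z_e)).$$
So $h$ is proper on the cone over $\mathbb D$, which contains $\mathrm{Sk}$, and vanishes there only at the vertex.

## 8. Periods and the skeleton

Fix $a\in\mathcal A$ and $T$ as above. Let $\Pi\subset\mathbb R$ be the $\mathbb Q$-span of the integrals of the forms $\operatorname{Re}\lambda_j$ along paths with ends in $T$ and interior outside $T$. It is countable.

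**Proposition 8.1.** *If $v\in\mathrm{Sk}$ and $h(v)=a$, then $v$ takes its values in $\Pi$. In particular $h:\mathrm{Sk}\to\mathcal A$ has countable fibres.*

*Proof.* By Theorem 2.1(b), $v$ is monomial, with weights $w_j\ge0$, in coordinates $x_1,\dots,x_n$ at a point where $\Omega$ is a unit times $\bigwedge dx_j/x_j$. Put $\partial_j=x_j\,\partial/\partial x_j$. Then
$$\big|\det\big(\sigma(\partial_i,\partial_j)\big)\big|_v=1.\tag{6}$$
Let $\chi:\mathbb R\to\mathbb Q$ be a $\mathbb Q$-linear map that kills $\Pi$. We must show that $\chi(w_j)=0$ for all $j$.

**Step 1: the field.** Represent $v$ as a limit of scaled points, obtaining $L\supset\mathbb C(N)$ and $V$. Let $\mathbf k$ be a large algebraically closed field containing $\mathbb C[[y_1,\dots,y_n]]$. The substitution $x_j\mapsto y_jt^{w_j}$ embeds the valued field $\mathbb C(N)$ in the Hahn series field $\mathbf K=\mathbf k((t^{\mathbb R}))$.

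This embedding extends to $L$. To see this, enlarge $L$ to a maximally complete algebraically closed field whose residue field has the same transcendence degree as $\mathbf k$. Match residual and value transcendence bases over $\mathbb C(N)$, and use the uniqueness of maximal immediate extensions in residue characteristic zero [Ka]. From now on $V$ is defined over $\mathbf K$.

Extend $y_j\,\partial/\partial y_j$ to $\mathbf k$ and let it act on coefficients. This extends $\partial_j$ to $\mathbf K$. Define one more derivation by $\partial_\chi(ct^s)=\chi(s)ct^s$. On $\mathbb C(N)$ it equals $\sum\chi(w_j)\partial_j$. All these derivations satisfy $|\partial g|\le|g|$. Moreover
$$|\partial_\chi g|<|g|\quad\text{if }\log|g|\in\Pi.\tag{7}$$

**Step 2: cocycles.** A *$\partial$-connection* on a fibre of $V$ is an additive map satisfying the Leibniz rule for $\partial$. Each basis determines one, namely the one that kills the basis. The connections form a locally constant torsor under $\operatorname{End}V$. Up to sign, its class $[\partial]\in H^1(C,\operatorname{End}V)$ is the class of $(\partial\rho)\rho^{-1}$.

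Hence $\sigma(\partial,\partial')$ is a constant multiple of $\int_C\operatorname{tr}([\partial]\cup[\partial'])$. This holds also for reducible $V$: in a basis adapted to a composition series, the trace is the sum of the traces on the factors. In Čech cohomology the integral is an integer combination of traces of products of values of the two cocycles. So $|\sigma(\partial,\partial')|$ is at most the product of their supremum norms.

Take a fine finite cover of $C$, and on each member a flat basis that is orthonormal at one point. The transition matrices and their inverses have entries of absolute value at most $1+o(1)$ as the mesh tends to zero. So $[\partial_j]$ has cocycles of norm at most $1+o(1)$. In particular $|\sigma(\partial_i,\partial_j)|\le1$.

**Step 3: $[\partial_\chi]$ has a cocycle of norm less than one.** Integrating $\operatorname{Re}\lambda_j$ from a point of $T$ gives a primitive $f_j$ that is well defined modulo $\Pi$. Call a splitting basis *normalized* if $\log\|e_j\|\equiv f_j$ modulo $\Pi$. Any splitting basis can be rescaled to be normalized.

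Suppose that two normalized bases split the norm on a non-critical path with interior point $y$. Write $e'_j=\sum g_{ij}e_i$. The ratios $\|g_{ij}e_i\|/\|e'_j\|$ are at most one on the path. If $\lambda_i\ne\lambda_j$, a nonzero ratio is strictly monotone, so it is less than one at $y$. If $\lambda_i=\lambda_j$ and the ratio is one, then $\log|g_{ij}|\in\Pi$ and (7) applies. In every case $\|(\partial_\chi g_{ij})e_i\|_y<\|e'_j\|_y$. Thus the two $\partial_\chi$-connections differ by an endomorphism of norm less than one at $y$.

Call a connection *good at $y\notin T$* if it differs by such an endomorphism from the connection of a normalized splitting basis near $y$. We have shown that the choice of basis does not matter. We have also shown that the connection of a normalized basis on a non-critical path is good at the interior points.

Now let $y_0\in T$, and let $\nabla_0$ be the connection of a basis orthonormal at $y_0$. We claim that $\nabla_0$ is good at all nearby points $y\ne y_0$. A non-critical ray from $y_0$ has a normalized splitting basis that is orthonormal at $y_0$. By (7), its connection differs from $\nabla_0$ by an endomorphism of norm less than one at $y_0$, hence near $y_0$. This proves the claim on the ray.

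In a coordinate $z$ at $y_0$, each nonzero difference of roots has the form $cz^\mu(1+o(1))\,dz/z$. A spiral $z=z_0e^{\zeta s}$ is non-critical near $y_0$ wherever all the numbers $\operatorname{Re}(c\zeta e^{i\mu\arg z})$ are nonzero. For $\zeta=1$ this excludes finitely many directions. Near any given direction it holds for some non-real $\zeta$. So finitely many non-critical rays cut a neighbourhood of $y_0$ into sectors, each swept near $y_0$ by non-critical arcs that cross both bounding rays.

On such an arc, compare $\nabla_0$ with the connection of a normalized splitting basis. The difference is a flat endomorphism, of norm less than one at both crossings. In this basis each of its matrix components has monotone norm along the arc. So its norm is less than one between the crossings. This proves the claim.

We can now cover $C$ by finitely many discs whose overlaps avoid $T$, each carrying a constant connection that is good outside $T$. After shrinking the discs, the differences form a cocycle of supremum norm less than one.

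**Step 4.** By Steps 2 and 3, $|\sigma(\partial_\chi,\partial_j)|<1$ for all $j$. By (6) and Step 2, the matrix $(\sigma(\partial_i,\partial_j))$ is invertible over the valuation ring. Hence $|\chi(w_j)|<1$ for all $j$. The absolute value is trivial on $\mathbb Q$, so $\chi(w_j)=0$. ∎

## 9. The skeleton and the Hitchin base

In this section $Z$ is also $\mathbb C^\times$-invariant. Then $h(Z)$ is a closed algebraic cone, and it contains $h(\mathrm{Sk})$.

For $0\ne p\in\mathbb C[N]$ define maps to $\mathcal A\times\mathbb R$ by
$$\Psi_R(x)=\big(R^{-1}\cdot h(x),\ R^{-1}\log|p(x)|\big),\qquad\Psi(v)=\big(h(v),-v(p)\big).$$
The set $\Psi(\mathrm{Sk})$ is closed, since $h$ is proper on $\mathrm{Sk}$.

**Lemma 9.1.** (a) *If a compact set $K$ misses $\Psi(\mathrm{Sk})$, then $\operatorname{vol}\Psi_R^{-1}(K)$ decays exponentially in $R$.*

(b) *If an open set $O$ meets $\Psi(\mathrm{Sk})$, then $\operatorname{vol}\Psi_R^{-1}(O)\gtrsim R^n$ for large $R$.*

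*Proof.* (a) On $\Psi_R^{-1}(K)$ we have $\ell\lesssim R$. Take $\delta$ small compared with the distance from $K$ to $\Psi(\mathrm{Sk})$, and take $P\ni p$ and $\epsilon$ as in Proposition 7.1. Choose a model over $\bar N$ on which $D$, $\operatorname{div}\Omega$ and all $\operatorname{div}q$, $q\in P$, lie in one snc divisor. Cover it by finitely many charts.

Suppose that $|x_j|\ge e^{-\epsilon'R}$ at $x$ for every component $\{x_j=0\}$ that is not a pole of $\Omega$. Let $v\in\mathrm{Sk}$ have weights $-R^{-1}\log|x_j|$ on the polar components. These weights are bounded, and
$$\big|R^{-1}\log|q(x)|+v(q)\big|\lesssim\epsilon'+R^{-1}\qquad(q\in P).$$
For small $\epsilon'$ and large $R$, Proposition 7.1 gives $\Psi_R(x)\notin K$. The remaining points with $\ell\lesssim R$ have volume $O(R^ne^{-2\epsilon'R})$.

(b) Let $\Psi(v)\in O$, and choose $P$, $\epsilon$ and a model in the same way. By Theorem 2.1(b), $v$ lies in an $n$-dimensional cone of $\mathrm{Sk}$. Take a small box in the interior of this cone near $v$. The points for which $(-R^{-1}\log|x_j|)_j$ lies in the box belong to $\Psi_R^{-1}(O)$. Their volume is $\asymp R^n$. ∎

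By (1) and Lemma 3.3, on any set where $R^{-1}\cdot h$ is bounded we have
$$|d(R^{-1}\cdot h)|\lesssim R^{-1}\qquad(R\ge1).\tag{8}$$

**Lemma 9.2.** *We have $\dim h(Z)=n/2$. Consequently $h(Z\setminus Z^0)$ is a proper subvariety of $h(Z)$.*

*Proof.* Put $m=\dim h(Z)$. A continuous map of a compact metric space with zero-dimensional fibres does not lower dimension [HW]. So Proposition 8.1 gives $2m\ge n$.

Suppose that $2m>n$. By induction on $n$, the set $h(Z\setminus Z^0)$ has dimension less than $m$. Choose a nonzero nonnegative form of top degree, with compact support in the smooth locus of $h(Z)$ and away from this set. Let $\eta_R$ be its pull-back by $R^{-1}\cdot h$.

The forms $\eta_R$ are closed, and they are cohomologous with compact support in $N^0$. So if $\omega_I$ is the Kähler form of $I$, the integral $\int\omega_I^{n-m}\wedge\eta_R$ is positive and independent of $R$. By (8) it is $O(R^{n-2m})$, a contradiction. ∎

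*Proof of Theorem 1.2.* Continuity, equivariance and properness were shown in §7.

If $U$ is a neighbourhood of a point of $h(Z)$, then $\operatorname{vol}h^{-1}(R\cdot U)=R^n\operatorname{vol}h^{-1}(U)$, which does not decay. Lemma 9.1(a), with $p=1$, shows that $h(\mathrm{Sk})=h(Z)$.

Now assume that the fibres are connected, and suppose that two points of $\mathrm{Sk}$ lie over $a$. Choose $p$ on which they differ. The values $-v(p)$ on the fibre form a countable compact set, by Proposition 8.1. So there is an interval $[s_0,s_1]$, with $s_0<s_1$, that misses this set and has points of it on both sides. Choose a small connected open neighbourhood $U$ of $a$ in $h(Z)$ such that $\bar U\times[s_0,s_1]$ misses $\Psi(\mathrm{Sk})$.

On $h^{-1}(R\cdot U)$ define
$$u=\max(0,\ R^{-1}\log|p|-s_0),\qquad\phi=\min\big(1,\ u/(s_1-s_0)\big).$$
By Lemma 9.1, each of the sets $\{\phi=0\}$ and $\{\phi=1\}$ has volume at least $cR^n$, for some $c>0$. The set $W=\{0<\phi<1\}$ has exponentially small volume. We show that this is impossible.

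Put $U'=U\setminus h(Z\setminus Z^0)$. The preimage of $U$ in the Dolbeault normalization is connected. Removing a proper analytic subset does not disconnect a normal space. So by Lemma 9.2, $h^{-1}(U')\subset N^0$ is connected and has full measure in $h^{-1}(U)$. Choose a compact connected set $Q\subset h^{-1}(U')$ whose complement in $h^{-1}(U)$ has volume less than $c/2$.

By (8) there is $\epsilon>0$ such that, for all $x\in Q$ and $t\ge1$, the ball $B(t\cdot x,10\epsilon t)$ has compact closure in $h^{-1}(t\cdot U')$. The metric is Ricci-flat. So on these balls we may use the Bishop–Gromov inequality and Buser's Poincaré inequality [Bu], with constants depending only on $n$.

By (1), the path $t\mapsto t\cdot x$ has bounded speed. Hence multiplying $t$ by a fixed factor close to one decreases $\operatorname{vol}B(t\cdot x,\epsilon t)$ by at most a fixed factor. After $O(\log R)$ steps we find that every ball $B=B(y,\epsilon R)$ with $y\in R\cdot Q$ has volume at least a fixed negative power of $R$. In particular $\operatorname{vol}W=o(\operatorname{vol}B)$, uniformly in $y$.

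The function $u$ is subharmonic, nonnegative and uniformly bounded. Caccioppoli's inequality gives $\int_{2B}|d\phi|^2\lesssim R^{-2}\operatorname{vol}B$. Let $\phi_B$ be the mean of $\phi$ on $B$. Since $d\phi$ vanishes almost everywhere outside $W$,
$$\int_B|\phi-\phi_B|\lesssim R\int_{2B}|d\phi|\lesssim(\operatorname{vol}W)^{1/2}(\operatorname{vol}B)^{1/2}=o(\operatorname{vol}B).$$
So $\phi_B$ is within $o(1)$ of $0$ or of $1$. It depends continuously on $y$, and $Q$ is connected. For each large $R$, the same alternative therefore holds for all $y$. Say $\phi_B=o(1)$; the other case is symmetric.

Cover $R\cdot Q$ by such balls whose concentric halves are disjoint. Their total volume is $O(R^n)$, so $\int_{R\cdot Q}\phi=o(R^n)$. Hence $\{\phi=1\}$ has volume at most $(c/2+o(1))R^n$, a contradiction.

Thus $h:\mathrm{Sk}\to h(Z)$ is a proper continuous bijection, hence a homeomorphism. ∎

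## 10. Applications

### 10.1. Non-compact varieties

Let $M$ be the complement of an snc divisor in a smooth connected projective variety $\bar M$. Let $\mu_1,\dots,\mu_s\in\pi_1(M)$ be meridians of its components.

**Corollary 10.1.** *Theorem 1.1 holds for the components of the relative character variety of $\pi_1(M)$ obtained by fixing a conjugacy class of finite order for each $\mu_j$.*

*Proof.* Let $k$ be a common multiple of the orders, and put $\Gamma=\pi_1(M)/\langle\!\langle\mu_j^k\rangle\!\rangle$. The elements of $G$ of order dividing $k$ form finitely many closed conjugacy classes. So the relative character variety is open and closed in $X(\Gamma,G)$.

It is well known that $\Gamma$ is a projective group; we recall the reason. It is the fundamental group of the stack of $k$-th roots of the boundary components. Let $\mathcal L_j$ be the tautological roots. The fibre product of the bundles $\mathbb P(\mathcal O^{\oplus3}\oplus\mathcal L_j^{\oplus3})$ has the same fundamental group, a projective coarse space, and trivial stabilizers outside codimension three. By the Lefschetz theorem [GoM], a general surface section is smooth and has fundamental group $\Gamma$. ∎

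### 10.2. The geometric P=W conjecture

*Proof of Theorem 1.3.* In each case the usual Hitchin map is a proper surjection of $Z$ onto an affine space of dimension $n/2$, and its general fibre is an abelian variety. See [Ni], [Si3] for $GL_r$, and [Li], [Fa], [DP] for semisimple groups. By Zariski's main theorem, all its fibres on the normalization are connected.

We check that the map $h$ of §4 can be taken to be this map followed by an injection. For $GL_r$ there is nothing to prove. For semisimple $G$, choose finitely many representations whose eigenvalues together determine semisimple conjugacy classes in the Lie algebra. Take a faithful sum of these with rapidly increasing multiplicities. Its eigenvalues determine those of each summand.

A twisted character variety is a component of $X(\Gamma',GL_r)$, where $\Gamma'$ is the group of the surface with one orbifold point of order $r$. The proof of Corollary 10.1 gives a projective variety with group $\Gamma'$ that maps onto this orbifold. Its harmonic bundles are pulled back from the orbifold. So $h$ is the usual Hitchin map followed by pull-back of differentials.

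Theorem 1.2 now identifies $\Sigma$ with $(h(Z)\setminus0)/\mathbb R_+=S^{n-1}$. Take a good model that is a log resolution of $(N^+,D^+)$. By Theorem 2.1(c), $\mathbb D$ has the homotopy type of $S^{n-1}$. The extended Hitchin map induces $\bar h:\mathbb D\to S^{n-1}$, which is a homeomorphism on $\Sigma\subset\mathbb D$. So $\bar h$ has degree $\pm1$ and is a homotopy equivalence.

It remains to compare $\bar h\circ\alpha$ with the Hitchin map, and we may do this on any good model. Given $\delta$, take $P$ and $\epsilon$ from Proposition 7.1, and an integer $m$ with $e^{-m/2}<\epsilon/4$. For $q\in P$, the fractional ideal $(q)+\mathcal O(-mH)$ is trivial on $\tilde N$. After blowing up over $D$, we may assume that all these ideals are invertible. Then
$$\log\max\big(|q(x)|,\ e^{-m\ell(x)/2}\big)=\max\big(-v_x(q),\ -m\ell(x)/2\big)+O(1).$$

Put $R=\ell(x)$. For large $R$, the scaled point $(x,R)$ and the valuation $v_x/R$ are $\epsilon$-close on $P$. Hence $R^{-1}\cdot h(x)$ and $h(v_x/R)$ are $\delta$-close. By Lemma 3.3, both lie in a compact subset of $h(Z)\setminus0$ that does not depend on $\delta$. For small $\delta$ their projections to the sphere are never antipodal, so the two maps are homotopic. ∎

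### 10.3. Serre's problem

Theorem 1.1 and the universality theorem of [KM] give the following.

**Corollary 10.2.** *Let $S$ be a normal, geometrically irreducible affine variety over $\mathbb Q$ with a real point. Suppose that $S$ is not rationally connected, or that its singularity at some real point is not symplectic. Then the Artin and Shephard groups attached to $S$ in [KM] are not fundamental groups of smooth complex projective varieties.*

For example, let $S$ be the cone over a smooth intersection of two quadrics in $\mathbb P^3$. All its germs are homogeneous quadratic cones, as [GM] and [Si1] require, but its vertex is not a rational singularity. Or let $S$ be an affine open subset of a product of two elliptic curves. Then $S$ is smooth of even dimension, and the obstruction cannot be seen in any of its analytic germs.

Jiang and Li [JL] have recently announced that every Kähler group is projective. Granting this, Theorem 1.1 and Corollary 10.2 hold for compact Kähler manifolds.

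## Bibliography

[AFF] A. Ayilliath-Kutteri, M. Farajzadeh-Tehrani, C. Frohman, *The geometric P=W conjecture and Thurston's compactification*, preprint, 2025.

[Ar] D. Arapura, *Geometry of cohomology support loci for local systems I*, J. Algebraic Geom. 6 (1997).

[BT] E. Bedford, B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).

[BS] G. Bellamy, T. Schedler, *Symplectic resolutions of character varieties*, Geom. Topol. 27 (2023).

[BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BJ] S. Boucksom, M. Jonsson, *Tropical and non-Archimedean limits of degenerating families of volume forms*, J. Éc. polytech. Math. 4 (2017).

[Bu] P. Buser, *A note on the isoperimetric constant*, Ann. Sci. ENS 15 (1982).

[CS] K. Corlette, C. Simpson, *On the classification of rank-two representations of quasiprojective fundamental groups*, Compos. Math. 144 (2008).

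[DDW] G. Daskalopoulos, S. Dostoglou, R. Wentworth, *On the Morgan–Shalen compactification of the SL(2,C) character varieties of surface groups*, Duke Math. J. 101 (2000).

[dFKX] T. de Fernex, J. Kollár, C. Xu, *The dual complex of singularities*, Adv. Stud. Pure Math. 74 (2017).

[DP] R. Donagi, T. Pantev, *Langlands duality for Hitchin systems*, Invent. Math. 189 (2012).

[EGZ] P. Eyssidieux, V. Guedj, A. Zeriahi, *Singular Kähler–Einstein metrics*, J. Amer. Math. Soc. 22 (2009).

[Fa] G. Faltings, *Stable G-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[Fu] A. Fujiki, *Hyperkähler structure on the moduli space of flat bundles*, Lecture Notes in Math. 1468 (1991).

[Go] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).

[GM] W. Goldman, J. Millson, *The deformation theory of representations of fundamental groups of compact Kähler manifolds*, Publ. Math. IHES 67 (1988).

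[GoM] M. Goresky, R. MacPherson, *Stratified Morse Theory*, Springer, 1988.

[Hi] N. Hitchin, *The self-duality equations on a Riemann surface*, Proc. London Math. Soc. 55 (1987).

[HW] W. Hurewicz, H. Wallman, *Dimension Theory*, Princeton, 1941.

[JL] T. Jiang, J. Li, *Projective realizations of Kähler groups*, arXiv:2611.39577.

[JM] M. Jonsson, M. Mustață, *Valuations and asymptotic invariants for sequences of ideals*, Ann. Inst. Fourier 62 (2012).

[Ka] I. Kaplansky, *Maximal fields with valuations*, Duke Math. J. 9 (1942).

[KM] M. Kapovich, J. Millson, *On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties*, Publ. Math. IHES 88 (1998).

[KNPS] L. Katzarkov, A. Noll, P. Pandit, C. Simpson, *Harmonic maps to buildings and singular perturbation theory*, Comm. Math. Phys. 336 (2015).

[Ko] J. Kollár, *Singularities of the Minimal Model Program*, Cambridge, 2013.

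[KS] M. Kontsevich, Y. Soibelman, *Affine structures and non-Archimedean analytic spaces*, Progr. Math. 244 (2006).

[Li] J. Li, *The space of surface group representations*, Manuscripta Math. 78 (1993).

[MMS] M. Mauri, E. Mazzon, M. Stevenson, *On the geometric P=W conjecture*, Selecta Math. 28 (2022).

[Mo] T. Mochizuki, *Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces*, J. Topol. 9 (2016).

[Na] Y. Namikawa, *Extension of 2-forms and symplectic varieties*, J. Reine Angew. Math. 539 (2001).

[NS] A. Némethi, S. Szabó, *The geometric P=W conjecture in the Painlevé cases via plumbing calculus*, IMRN (2022).

[Ni] N. Nitsure, *Moduli space of semistable pairs on a curve*, Proc. London Math. Soc. 62 (1991).

[Pa] A. Parreau, *Compactification d'espaces de représentations de groupes de type fini*, Math. Z. 272 (2012).

[Pay] S. Payne, *Boundary complexes and weight filtrations*, Michigan Math. J. 62 (2013).

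[Si1] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHES 75 (1992).

[Si2] C. Simpson, *Subspaces of moduli spaces of rank one local systems*, Ann. Sci. ENS 26 (1993).

[Si3] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety II*, Publ. Math. IHES 80 (1994).

[Si4] C. Simpson, *The dual boundary complex of the SL₂ character variety of a punctured sphere*, Ann. Fac. Sci. Toulouse 25 (2016).

[Sp] M. Spinaci, *Deformations of twisted harmonic maps and variation of the energy*, Math. Z. 278 (2014).

[Su1] T. Su, *Cell decomposition and dual boundary complexes of character varieties*, preprint, 2023.

[Su2] T. Su, *Log Calabi–Yau compactifications of relative character varieties*, arXiv:2611.39056.

[Ve] M. Verbitsky, *Hypercomplex varieties*, Comm. Anal. Geom. 7 (1999).

[Vi] E. Vinberg, *On invariants of a set of matrices*, J. Lie Theory 6 (1996).

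[Wh] J. P. Whang, *Global geometry on moduli of local systems for surfaces with boundary*, Compos. Math. 156 (2020).

[Zh] Q. Zhang, *Rational connectedness of log Q-Fano varieties*, J. Reine Angew. Math. 590 (2006).
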